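# The Bruinier–Kudla–Yang intersection formula at all primes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yang computed the arithmetic intersection of the first Hirzebruch–Zagier divisor with a quartic CM cycle. Bruinier, Kudla and Yang conjectured a generalization to orthogonal Shimura varieties. Andreatta, Goren, Howard and Madapusi Pera proved it outside a finite set of bad primes. We prove it at every prime, for every CM field of degree at least four and every even lattice. On Hilbert modular surfaces, this gives an exact formula for every Hirzebruch–Zagier divisor and every non-biquadratic quartic CM field, including non-maximal orders. The main new ingredient is an integral formula for the length to which a special endomorphism lifts.

## 1. Introduction

### 1.1. Previous results

Bruinier and Yang [BY] conjectured a formula $\mathcal T_m\cdot\mathcal{CM}(K)=\frac12b_m$ on the Hilbert modular surface of $\mathbb Q(\sqrt D)$. Here $D\equiv1\pmod 4$ is prime, and $K$ is a quartic CM field of discriminant $D^2\tilde D$, with $\tilde D\equiv 1\pmod 4$ squarefree.

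Assuming that $\mathcal O_K$ is free over $\mathcal O_{\mathbb Q(\sqrt D)}$, Yang proved this for $m=1$ [Y1], and for all $m$ when $\tilde D$ is prime [Y2]. Howard and Yang [HY] treated maximal orders in more general quartic fields, under local hypotheses. For the first Humbert surface, Lauter and Viray [LV] gave a bound that is exact in many cases.

Bruinier, Kudla and Yang [BKY] extended the conjecture to CM fields of any degree. The strongest result on it known to me is that of Andreatta, Goren, Howard and Madapusi Pera [AGHM]. They take a maximal lattice and prove the formula at *good* primes, where the lattice is suitably adapted to the ring of integers of the CM field [AGHM, Definition 5.3.3]. Their height formula [AGHM, Theorem B] therefore holds only up to an undetermined $\mathbb Q$-linear combination of logarithms of bad primes.

For the related small CM cycles on unitary Shimura varieties, Guo [Gu] recently treated general embeddings using quasi-canonical lifts, under ramification hypotheses.

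### 1.2. New results

Let $E$ be a CM field whose maximal real subfield $F$ has degree $d\ge2$. Let $\chi$ be the quadratic character of $E/F$.

Let $(V,\mathcal Q)$ be a hermitian line over $E$: thus $V\cong E$, and $\mathcal Q(x)$ is an $F^\times$-multiple of $x\bar x$. Assume that $\mathcal Q$ is negative at exactly one real place. Then $Q=\operatorname{Tr}_{F/\mathbb Q}\mathcal Q$ has signature $(2d-2,2)$.

Let $L\subset V$ be **any** lattice with $Q(L)\subset\mathbb Z$. It need not be maximal, nor stable under $\mathcal O_F$. The integral model of its GSpin Shimura variety carries special divisors $\mathcal Z(m,\mu)$, for $m>0$ and $\mu\in L^\vee/L$. It also receives a map from the big CM cycle $\mathcal Y$, a stack over $\mathcal O_E$. We recall the definitions in §3.3. Write $\deg\mathcal Y$ for the degree of the generic fibre over $E$, with points weighted by $1/|\mathrm{Aut}|$.

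Let $\psi$ be the standard additive character of $\mathbb Q$ composed with $\operatorname{Tr}_{F/\mathbb Q}$. A Schwartz function $\phi$ on $V\otimes\mathbb A_f$ defines the standard section $\omega_\psi(g)\phi(0)|a(g)|^s$. Here $\omega_\psi$ is the Weil representation, and $a(g)$ comes from the Iwasawa decomposition for $\mathrm{SL}_2(\widehat{\mathcal O}_F)$. Adding the weight-one sections at infinity gives the incoherent Hilbert Eisenstein series $\mathcal E(\tau,s,\phi)$ of [BKY], taken without a normalizing $L$-factor. For totally positive $\alpha\in F$, write
$$\mathcal E'_\alpha(\tau,0,\phi)=-c(\alpha,\phi)\,e^{2\pi i\operatorname{Tr}(\alpha\tau)}.$$

Let $\mathrm{Diff}(\alpha)$ be the set of finite primes at which $V$ does not represent $\alpha$. Then $c(\alpha,\phi)=0$ unless this set is a single prime, necessarily nonsplit in $E$. With $\phi_\mu$ the characteristic function of $\mu+\widehat L$, put
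$$c_{L,\mathfrak p}(m,\mu)=\sum_{\substack{\alpha\gg0,\ \operatorname{Tr}\alpha=m\\ \mathrm{Diff}(\alpha)=\{\mathfrak p\}}}c(\alpha,\phi_\mu),\qquad c_L=\sum_{\mathfrak p}c_{L,\mathfrak p}.$$

**Theorem A.** *For every prime $\mathfrak P$ of $E$, lying over a prime $\mathfrak p$ of $F$, and all $m>0$ and $\mu\in L^\vee/L$,*
$$(\mathcal Z(m,\mu)\cdot\mathcal Y)_{\mathfrak P}=\deg\mathcal Y\cdot c_{L,\mathfrak p}(m,\mu).$$

The left side is the contribution of $\mathfrak P$ to the arithmetic intersection number, including the logarithm.

**Corollary B.** *Theorem B of [AGHM] holds without an error term. In its notation, for every harmonic Maass form $f$ of weight $2-d$ with integral principal part,*
$$\frac{[\widehat{\mathcal Z}(f):\mathcal Y]}{\deg\mathcal Y}=\frac{-\mathcal L'(0,\xi(f))+a(0,0)\,c_f^+(0,0)}{\Lambda(0,\chi)}.$$

Now let $F_0$ be a real quadratic field of any discriminant $D$. Let $\mathcal H/\mathbb Z$ be the moduli stack of principally polarized abelian surfaces with real multiplication by $\mathcal O_{F_0}$. Let $\mathcal T_m$ be the flat closure of the Hirzebruch–Zagier divisor $T_m$.

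Let $K\supset F_0$ be a non-biquadratic quartic CM field, and let $\mathcal O\supset\mathcal O_{F_0}$ be an order of $K$. Let $\mathrm{CM}(\mathcal O)$ be the set of $S\in\mathcal H(\mathbb C)$ equipped with an extension of the action to $\mathcal O$. Let $\mathcal{CM}(\mathcal O)$ be the flat closure of the resulting cycle. Each such $S$ determines a lattice $L_S$ in a hermitian line over its reflex field (§4).

**Theorem C.** *For all such $F_0$, $K$, $\mathcal O$ and all integers $m\ge1$,*
$$\mathcal T_m\cdot\mathcal{CM}(\mathcal O)=\frac18\sum_{S\in\mathrm{CM}(\mathcal O)}\frac1{|\operatorname{Aut}S|}\sum_{\mu\in L_S^\vee/L_S}c_{L_S}(m/D,\mu).$$

### 1.3. Method and credit

Earlier proofs evaluate lifting lengths and Whittaker derivatives separately, which requires an explicit lattice. We show that both are given by the same integral.

The guiding idea is Artin's [Ar]: the obstruction to lifting a line bundle on a K3 surface is a point of the formal Brauer group. We realize an analogue of that group as a disc inside a one-dimensional $p$-divisible group, using the theory of Fargues [Fa] and Scholze–Weinstein [SW]. Lattice duality then determines the radius of the disc.

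Analytic Brauer groups also appear in [Ge]. The integral (2.2) is in the spirit of Q. Li's formula [Li]. The use of Breuil–Kisin modules follows [AGHM], and the global unfolding follows [Ku, HY, AGHM].

## 2. The local theorem

The notation of this section is local. The prime $p=2$ is allowed.

### 2.1. Statement

Let $k=\overline{\mathbb F}_p$, $W=W(k)$ and $K_0=W[1/p]$. Let $K/K_0$ be a finite extension with uniformizer $\varpi$. Let $C$ be the completion of $\overline K$, with valuation $v(p)=1$.

Let $E/F$ be a quadratic extension of $p$-adic fields. Let $|\cdot|$ be the normalized absolute value of $F$, let $q$ be its residue cardinality, and let $\mathfrak p^\delta$ be its different over $\mathbb Q_p$. Put
$$\rho_0=q^{\delta+1},\qquad \mathcal K(a)=\max\bigl(0,\ |a|^{-1}-\rho_0^{-1}\bigr).$$
On a hermitian line $(V,\mathcal Q)$ over $E$, let $d\ell$ be the Haar measure for which $(V\smallsetminus0)/p^{\mathbb Z}$ has volume one under $d\ell/|\mathcal Q(\ell)|$.

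Let $X$ be a $p$-divisible group over $\mathcal O_K$. Let $N\subset\operatorname{End}(T_pX)$ be a Galois-stable $\mathbb Z_p$-submodule satisfying two conditions.

* **(L1)** For $x\in N$, the square $x\circ x$ is a scalar $Q(x)$. The form $[x,y]=xy+yx$ is perfect on $N$.
* **(L2)** There is an orthogonal decomposition $N[1/p]=V\oplus U$, with trivial Galois action on $U$. Here $V$ is a hermitian line over $E$ and $Q|_V=\operatorname{Tr}\mathcal Q$. Galois acts on $V$ through norm-one elements of $E$. The Hodge–Tate weights are $1$ and $-1$ at one conjugate pair of embeddings, and zero at all others.

The isocrystal $D_{\rm cris}(V)$ has rank one over $E\otimes K_0$, so it is isoclinic. It is self-dual, so its slope is zero. Hence $\mathbb V=D_{\rm cris}(V)^{\varphi=1}$ is a hermitian line over $E$. Set
$$\mathcal D=\mathbb V\oplus U\subset\operatorname{End}^0(X_k),\qquad \Lambda=\mathcal D\cap\operatorname{End}(X_k).$$
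For $x\in\Lambda$, let $\lambda(x)$ be the supremum of $v(\varpi^a)$ over those $a$ for which $x$ lifts to $X\bmod\varpi^a$. For $x\in\mathcal D\smallsetminus\Lambda$, put $\lambda(x)=0$.

**Theorem 2.1.** *The hermitian lines $\mathbb V$ and $V$ are not isomorphic. For $x\in\mathbb V$ and $\nu\in U$,*
$$\lambda(x+\nu)=\int_{\{\ell\in V:\ \ell+\nu\in N\}}\mathcal K\bigl(\mathcal Q(x)-\mathcal Q(\ell)\bigr)\,d\ell .$$

For example, suppose that $E/F$ is unramified and $N\cap V$ is a self-dual $\mathcal O_E$-lattice. For $\nu=0$ and $x\in\Lambda$, the integral equals $\frac12v(\mathfrak p)(\operatorname{ord}\mathcal Q(x)+\delta+1)$. This is the formula of Gross [Gr] and [AGHM].

### 2.2. Period rings

For a perfectoid $C$-algebra $R$, put $A(R)=W(R^{\flat\circ})$ and $B(R)=B^+_{\rm cris}(R^\circ)$, with Fontaine's map $\theta:B(R)\to R$. Write $A=A(C)$ and $B=B(C)$. Fix a basis $\epsilon$ of $\mathbb Z_p(1)$, and put
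$$\eta=[\epsilon]-1,\qquad \xi=\eta/\varphi^{-1}(\eta),\qquad t=\log[\epsilon],\qquad B_e=B[1/t]^{\varphi=1}.$$
The element $t/\eta$ is a unit of $B$. The map $g\mapsto\log[g]$ identifies $1+R^{\flat\circ\circ}$ with $B(R)^{\varphi=p}$, and $\theta(\log[g])=\log g^\sharp$ [SW, Theorem A and §3.5].

Throughout, $C'$ denotes an arbitrary complete algebraically closed extension of $C$. For $0\ne Y\in\mathcal O_{C'}^\flat$, we have
$$B(C')\cap A(C')[1/\eta]=A(C'),\qquad A(C')\cap[Y]B(C')=[Y]A(C').\tag{2.1}$$

For the first equality, an element of $A(C')\cap\eta B(C')$ is killed by every $\theta\varphi^n$ with $n\ge0$. It is therefore divisible by $\eta$ in $A(C')$ [BMS, Lemma 3.23]. Now iterate.

For the second, the valuations $\sum[a_i]p^i\mapsto\inf_i(v(a_i)+i\tau)$, for $0<\tau\le1$, extend to $A_{\rm cris}$ and are nonnegative there. If $\sum[a_i]p^i\in[Y]p^{-n}A_{\rm cris}$, letting $\tau\to0$ gives $v(a_i)\ge v(Y)$ for every $i$.

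### 2.3. A one-dimensional formal group

Fix nonzero $\ell_0\in V$ and $x_0\in\mathbb V$, and write $x_0=\omega\ell_0$ with $\omega\in E\otimes B_e$. Then
$$\omega\bar\omega=c:=\mathcal Q(x_0)/\mathcal Q(\ell_0)\in F^\times.$$
Consider $\omega$ in $E\otimes B_{\rm dR}=\prod_{E\to\overline K}B_{\rm dR}$. By (L2), it has a simple pole at one embedding $\sigma$, has a simple zero at $\bar\sigma$, and is a unit elsewhere.

Let $\Xi\subset V\otimes C$ be the $\sigma$-eigenline. Define
$$G(R)=\{g\in N\otimes(1+R^{\circ\circ}):\log g\in\Xi\otimes_C R\},$$
$$\widetilde G=\{x\in N\otimes t^{-1}B^{\varphi=p}:\theta(tx)\in\Xi\}.$$
We write $G$ additively. The space $\widetilde G$ contains $N[1/p]$ and $\mathcal D$. The map
$$\pi:\widetilde G\to G(C),\qquad t^{-1}\log[g]\mapsto g^\sharp$$
has kernel $N$.

Put $L=N\cap V$. By [SW, Theorem B and §§5.1–5.2], the pair $(L,\Xi)$ comes from a one-dimensional $p$-divisible group $\mathcal G$ over $\mathcal O_C$, of height $h=[E:\mathbb Q_p]$. It has the following properties.

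* Its generic fibre and its universal cover $\widetilde{\mathcal G}$ are given by the formulas for $G$ and $\widetilde G$, with $L$ in place of $N$. In particular, $\widetilde G=\widetilde{\mathcal G}\oplus U$.
* $\operatorname{End}^0(\mathcal G\bmod p)$ is the endomorphism algebra of the associated bundle on the Fargues–Fontaine curve. Concretely, it consists of the $B_e$-linear endomorphisms of $V\otimes B_e$ preserving the lattice $\{x\in V\otimes t^{-1}B^+_{\rm dR}:\theta(tx)\in\Xi\}$.

No proper $\mathbb Q_p$-subspace of $V$ contains $\Xi$ after extension to $C$, so $\mathcal G$ is connected. It is thus a one-dimensional formal group, and $\operatorname{End}^0(\mathcal G\bmod p)$ is a division algebra.

For $g\in G(C')$, let $v(g)$ be the valuation of its coordinate if $g$ lies in $\mathcal G$, and zero otherwise. For $x\in\mathbb V$, $\nu\in U$ and $0\le\rho\le\infty$, put
$$\operatorname{dist}(x+\nu)=\min_{\ell\in V,\ \ell+\nu\in N}|\mathcal Q(x)-\mathcal Q(\ell)|,\qquad \Psi(\rho)=\int_L\frac{d\ell}{\max(\rho,|\mathcal Q(\ell)|)}.$$
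The minimum of the empty set is $\infty$. The function $\Psi$ is a strictly decreasing bijection of $[0,\infty]$.

**Proposition 2.2.** *The form $\mathcal Q'(x+\ell)=\mathcal Q(x)-\mathcal Q(\ell)$ on $\mathbb V\oplus V$ is anisotropic, so $\mathbb V\not\cong V$. For every $x\in\mathcal D$,*
$$v(\pi x)=\Psi(\operatorname{dist}x).$$

*Proof.* Define $J(b\ell_0)=\omega\bar b\ell_0$ for $b\in E\otimes B_e$. The orders of $\omega$ show that $J$ preserves the lattice above. It is $E$-antilinear, and $J^2=c$. So the quaternion algebra $\mathbb D=E\oplus EJ$ embeds in $\operatorname{End}^0(\mathcal G\bmod p)$, and is a division algebra. Moreover,
$$\mathbb D\ell_0=\mathbb V\oplus V,\qquad \mathcal Q'(b\ell_0)=\operatorname{Nrd}(b)\mathcal Q'(\ell_0)\quad(b\in\mathbb D).$$
This proves anisotropy.

For nonzero $y\in\widetilde{\mathcal G}$, the sequence $p^{nh}v(\pi(p^{-n}y))$ is eventually constant. Call its limit $v^\flat(y)$. Let $\|y\|$ be a constant multiple of $1/v^\flat(y)$, normalized by $\|\ell_0\|=|\mathcal Q(\ell_0)|$. This function is ultrametric.

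A quasi-isogeny of height $i$ multiplies $\|\cdot\|$ by $p^{-i}$. The resulting homomorphism $\mathbb D^\times\to p^{\mathbb Z}$ kills the units of the maximal order and sends $p$ to $p^{-h}$. It is therefore $|\operatorname{Nrd}|$. Hence $\|y\|=|\mathcal Q'(y)|$ on $\mathbb V\oplus V$.

For $y\in\widetilde{\mathcal G}\smallsetminus L$, Weierstrass preparation for $[p^n]$ gives
$$v(\pi y)=\sum_{\ell\in L/p^nL}v\bigl(\pi(p^{-n}(y-\ell))\bigr).$$
For large $n$, uniformly in $\ell$, the summand equals $p^{-nh}v^\flat(y-\ell)$. Thus, for some Haar measure $d'\ell$ independent of $y$,
$$v(\pi y)=\int_L\|y-\ell\|^{-1}\,d'\ell.\tag{2.2}$$

If $y$ has minimal norm in $y+L$, then $\|y-\ell\|=\max(\|y\|,\|\ell\|)$ for all $\ell\in L$. To determine the measure, choose a nonzero $y\in\mathbb V\oplus V$ of minimal norm in $y+V$, and multiply it by a large power of $p$. Then (2.2) gives
$$1=v(\pi(py))-v(\pi y)=\int_{p^{-1}L\smallsetminus L}\frac{d'\ell}{|\mathcal Q(\ell)|}.$$
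So $d'\ell=d\ell$.

Finally, let $x\in\mathbb V$ and $\nu\in U$. If no $\ell\in V$ satisfies $\ell+\nu\in N$, then $\pi(x+\nu)\notin\mathcal G$, and both sides of the assertion vanish. If $x+\nu\in N$, both sides are infinite. Otherwise, choose $\ell$ attaining $\operatorname{dist}(x+\nu)$ and apply (2.2) to $y=x-\ell$. ∎

### 2.4. Breuil–Kisin modules

Let $\mathfrak S=W[[u]]$, and let $f(u)$ be the Eisenstein polynomial of $\varpi$. Map $\mathfrak S\to A$ by $u\mapsto[\varpi^\flat]$.

Kisin's tensor functor attaches a finite free $\mathfrak S$-module $\mathfrak M(T)$ to a crystalline lattice $T$. Put $P(T)=\varphi^*\mathfrak M(T)$. The structure map identifies $P(T)[1/f]$ with $\mathfrak M(T)[1/f]$, and Frobenius is the map $z\mapsto1\otimes z$ from $\mathfrak M(T)$ to $P(T)$. We use the following results.

* **(BK1)** We have $(P(T)/u)[1/p]=D_{\rm cris}(T)$ and $(P(T)/f)[1/p]=D_{\rm dR}(T)$. The Hodge filtration is induced by $P(T)\cap f^i\mathfrak M(T)$ [Ki, Theorem 1.2.1].
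* **(BK2)** Compatibly with Frobenius and crystalline comparison,
$$P(T)\otimes A[1/\eta]=T\otimes A[1/\eta],\qquad P(T)\otimes B=D_{\rm cris}(T)\otimes B.$$
The second identification reduces modulo $u$ to the one in (BK1) [Ki, §1.2; BMS, §4].
* **(BK3)** Put $\mathfrak H=\mathfrak M(T_pX)$. The endomorphisms of $X\bmod\varpi^a$ are the endomorphisms of $\mathfrak H/u^a$ commuting with Frobenius. This is compatible with changing $a$, and with Dieudonné theory when $a=1$ [La1, §§6–7; La2].

Write
$$\mathfrak M=\mathfrak M(N),\quad P=P(N),\quad P^0=P\cap\mathfrak M,\quad M=P\otimes A,\quad M^0=\{z\in M:\varphi z\in M\}.$$
Then $M\otimes B=\mathcal D\otimes B$, and $\varphi$ acts trivially on $\mathcal D$. Consequently,
$$\Sigma(w)=\sum_{n\ge0}\varphi^nw$$
converges for $w\in[Y]M\otimes B(R)$ whenever $Y\in R^{\flat\circ\circ}$.

**Lemma 2.3.**

1. *We have $P/P^0\cong\mathcal O_K$ and $M^0=P^0\otimes A$. The same holds over $C'$.*
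2. *We have $\eta M\subset N\otimes A$ and $\varphi^{-1}(\eta)M^0\subset N\otimes A$. The map $z\mapsto\theta(tz)$ embeds $M/M^0\cong\mathcal O_C$ in $\Xi$.*
3. *We have $\Lambda=\mathcal D\cap P/uP$. If $\lambda(x)=v(\varpi^a)$ with $1\le a<\infty$, then $x=z+\Sigma(u^ae)$, where $z\in P^0$ and $e\in P$ generates $P/P^0$.*

*Proof.* By functoriality, $xy+yx$ is a perfect scalar-valued pairing on $\mathfrak M$. So $\mathfrak M\to\operatorname{End}(\mathfrak H)$ remains injective modulo $(p,u)$, and its image is a direct summand. Likewise, $P$ is a direct summand of $\operatorname{End}(\varphi^*\mathfrak H)$. This gives $\Lambda=\mathcal D\cap P/uP$.

(1) Let $H=\varphi^*\mathfrak H/f\varphi^*\mathfrak H$. Its Hodge filtration is the direct summand $H^0=\mathfrak H/f\varphi^*\mathfrak H$. The module $P^0$ is the kernel of
$$\beta:P\to\operatorname{Hom}_{\mathcal O_K}(H^0,H/H^0).$$
By (L2), the image of $\beta$ has rank one.

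Choose a primitive vector $y$ in the line $\mathrm{Fil}^1(P/fP)$, and choose $e\in P/fP$ with $[e,y]=1$. Since $y$ kills $H^0$, the composite $ye$ is the identity on $H^0$. So $\beta(e)$ is nonzero modulo $\varpi$. The image of $\beta$ is therefore a rank-one direct summand. It follows that $P/P^0\cong\mathcal O_K$, and that $\beta\otimes A$ has kernel $P^0\otimes A$.

For $z\in M$, the condition $\varphi z\in M$ is equivalent to $z\in\mathfrak M\otimes A$. This in turn is equivalent to $\beta(z)=0$.

(2) Since $t\mathcal D\subset N\otimes B$, (BK2) and (2.1) give $\eta M\subset N\otimes A$. For $z\in M^0$, apply this to $\varphi z$ to get the second inclusion. In particular, $\theta(tM^0)=0$. Finally, $\theta(tM)$ and $\theta(t\mathcal D)$ have the same span, namely $\Xi$.

(3) Let $\tilde x\in P\otimes K_0[[u]]$ be the unique $\varphi$-invariant lift of $x$. We claim that $x$ lifts modulo $\varpi^a$ exactly when $\tilde x\equiv z\pmod{u^a}$ for some $z\in P^0$.

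This condition is sufficient by (BK3). Conversely, if $x$ lifts, then $\tilde x$ preserves $\mathfrak H/u^a$. Being $\varphi$-invariant, it also preserves $\varphi^*\mathfrak H/u^a$. So $\tilde x\equiv z$ for some $z\in P$ with $\beta(z)\equiv0\pmod{\varpi^a}$. Since the image of $\beta$ is a direct summand, we can change $z$ by an element of $u^aP$ to arrange $z\in P^0$. This proves the claim.

Now $\varphi z-z=u^ae$ for some $e\in P$, and $\tilde x\equiv z+u^ae\pmod{u^{a+1}}$. If $e\in P^0+uP$, then $x$ would lift further. Hence $e$ generates $P/P^0$.

The element $z+\Sigma(u^ae)$ is $\varphi$-invariant, so it lies in $(\mathcal D\otimes B)^{\varphi=1}=\mathcal D$. It reduces to $x$, so it equals $x$. ∎

### 2.5. Lifting lengths as valuations on $\mathcal G$

Let $R$ be either $C'$ or the ring of functions on a closed perfectoid disc with coordinate $Y\in R^{\flat\circ}$. Suppose that $s\in M\otimes B(R)$ satisfies
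$$w:=(1-\varphi)s\in M\otimes A(R).$$
We attach to $s$ a point $\kappa(s)\in G(R)$.

By Lemma 2.3(2), we may view $ts$ in $N\otimes B(R)$ and $\eta w$ in $N\otimes A(R)$. The equation
$$\xi y-\varphi y=\eta w$$
has a solution $y\in N\otimes A(\widetilde R)$ over a pro-finite-étale Galois cover $\widetilde R$ of $R$. Indeed, solving successively modulo powers of $p$ requires only roots of monic polynomials $Z^p-\bar\xi Z+a$, which are étale over the tilt. Locally, $y$ is unique up to $\varphi^{-1}(\eta)N$.

The equation shows that $ts-(t/\eta)\xi y$ lies in $N\otimes B(\widetilde R)^{\varphi=p}$. Write it as $\log[g]$. Changing $y$ changes this element by $tN$, which does not change $g^\sharp$. Thus $g^\sharp$ descends to $R$, and we put $\kappa(s)=g^\sharp$. The construction has four properties.

* **(i)** It is additive and commutes with evaluation at points. Also, $\log\kappa(s)=\theta(ts)$.
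* **(ii)** For $x\in\mathcal D$, we have $\kappa(x)=\pi x$: take $y=0$. For $z\in M^0$, we have $\kappa(z)=0$: take $y=\varphi^{-1}(\eta)z$.
* **(iii)** If $R=C'$ and $\kappa(s)=0$, then $s\in M\otimes A(C')$. Indeed, $s-y/\varphi^{-1}(\eta)\in N$, so (BK2) and (2.1) apply.
* **(iv)** On a disc, if $\kappa(s)$ vanishes at $Y=0$, then it takes values in $\mathcal G$. Indeed, its image in $(N/L)\otimes(1+R^{\circ\circ})$ has logarithm zero. That image is therefore torsion, hence constant.

We also need an elementary fact.

> **(∗)** Suppose a function has no zero, over any $C'$, on a closed perfectoid annulus. Then its valuation is an affine function of $v(Y)$. If it has no zero on a closed perfectoid disc, its valuation is constant.

To see this, note that the function is a unit, because it vanishes nowhere on the Berkovich spectrum. Its Gauss valuations, and those of its inverse, are concave functions of $v(Y)$ with sum zero. So both are affine. On a disc both are nondecreasing, hence constant. Pointwise valuations are at least the Gauss valuations, for both the function and its inverse, so equality holds.

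For $e\in M$ and $v(Y)>0$, put
$$\gamma_e(Y)=\kappa(\Sigma([Y]e)).$$
By (iv), this is an analytic map from the open perfectoid unit disc to $\mathcal G$.

**Lemma 2.4.** *There is a constant $r\ge0$ such that $v(\gamma_e(Y))\ge v(Y)+r$ for all $e\in M$. Equality holds if $e$ generates $M/M^0$.*

*Proof.* Every element of $M$ is a difference of two generators. By additivity, we may assume that $e$ is a generator.

We first show that $\gamma_e(Y)\ne0$ for $Y\neq0$. Suppose otherwise, and extend scalars to the field of $Y$. By (iii), $s=\Sigma([Y]e)$ lies in $M$. Since $\varphi s=s-[Y]e$, it lies in $M^0$.

By (2.1), $s=[Y]s_1$ with $s_1\in M$. Since $M/M^0$ is torsion-free over $\mathcal O_{C'}$, we have $s_1\in M^0$. Then
$$e=s_1-[Y]^{p-1}\varphi s_1\in M^0+[Y]^{p-1}M,$$
contradicting the choice of $e$.

By (∗), $v(\gamma_e(Y))$ is affine in $v(Y)$. We compute it near $Y=0$. By (i),
$$\log\gamma_e(Y)=\sum_{n\ge0}(Y^\sharp)^{p^n}\theta(t\varphi^ne).$$
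The coefficients are bounded, and the first is nonzero. Near the origin, the logarithm of $\mathcal G$ preserves valuations, measured with respect to $\operatorname{Lie}\mathcal G\subset\Xi$. Hence
$$v(\gamma_e(Y))=v(Y)+r,\qquad r=v(\theta(te)).$$
By Lemma 2.3(2), $r$ does not depend on the generator. Letting $v(Y)\to0$ shows that $r\ge0$. ∎

**Proposition 2.5.** *For $x\in\mathcal D$, we have $\lambda(x)=\max(0,v(\pi x)-r)$.*

*Proof.* Suppose first that $x\in\Lambda$. If $\lambda(x)=\infty$, then $x\in N$ and $\pi x=0$. Otherwise, Lemma 2.3(3) and (ii) give $\pi x=\gamma_e((\varpi^\flat)^a)$ for a generator $e$. Lemma 2.4 then gives $v(\pi x)=\lambda(x)+r$.

It remains to show that $v(\pi x)>r$ implies $x\in\Lambda$. Fix a generator $e$. The point $\gamma_e(Y)-\pi x$ has valuation $v(\pi x)$ at $Y=0$. When $v(Y)$ is small, it has the smaller valuation $v(Y)+r$. By (∗), it vanishes at some point $Y$ over some $C'$.

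By (iii), $x-\Sigma([Y]e)\in M\otimes A(C')$. Apply the map $B(C')\to W(k')[1/p]$, where $k'$ is the residue field. This map kills $u$ and $[Y]$. We obtain $x\in(P/uP)\otimes W(k')$, and so $x\in\Lambda$. ∎

### 2.6. Determining $r$

**Lemma 2.6.** *If $x$ lies in the dual lattice $\Lambda^\vee$, then $v(\pi x)\ge r$.*

*Proof.* The sum $\sum_{n\ge0}\varphi^n(P/uP)$ is a $\varphi$-stable lattice in the slope-zero isocrystal $\mathcal D\otimes K_0$. It therefore equals $\Lambda'\otimes W$ for a lattice $\Lambda'\subset\mathcal D$. Since $P/uP$ is self-dual, $\Lambda'^\vee\subset\Lambda$. Hence $\Lambda^\vee\subset\Lambda'$.

By (BK2), we can therefore write
$$x=\sum_{n=0}^j\varphi^ne_n+y,\qquad e_n\in P,\quad y\in uM\otimes B.$$
Work on the *closed* perfectoid unit disc. Put $b=[Y]-[Y]^p$ and $b_n=\varphi^{-n}b$, and define
$$s=[Y]x+\sum_{n=0}^j\sum_{i=0}^{n-1}\varphi^i(b_ne_n)-\Sigma(by).$$
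Telescoping gives
$$(1-\varphi)s=\sum_nb_ne_n=:w\in M\otimes A(R).$$
So $\kappa(s)$ is defined. We have $s=0$ at $Y=0$ and $s=x$ at $Y=1$. By (iv), $\kappa(s)$ takes values in $\mathcal G$, so its coordinate is a function on the closed disc.

At a $C$-point with $v(Y)>0$, both $s$ and $w$ are divisible by $[Y^{1/p^j}]$. Thus $\varphi^ns\to0$ and $s=\Sigma(w)$. Lemma 2.4 gives $v(\kappa(s))>r$ at every such point.

By continuity of Gauss valuations, all coefficients of the coordinate of $\kappa(s)$ have valuation at least $r$. Evaluating at $Y=1$ proves the lemma. ∎

*Proof of Theorem 2.1.* Define $\rho\in(0,\infty]$ by $\Psi(\rho)=r$. Propositions 2.2 and 2.5 and Lemma 2.6 give
$$\Lambda=\{\operatorname{dist}<\rho\},\qquad \Lambda^\vee\subset\{\operatorname{dist}\le\rho\}.\tag{2.3}$$
We show that $\rho=\rho_0$.

The form $\mathcal Q'$ on $\mathbb V\oplus V$ is an anisotropic quaternary form over $F$. Hence $\mathfrak B=\{|\mathcal Q'|<\rho_0\}$ is a lattice on which $\operatorname{Tr}\mathcal Q'$ is integral. Its dual is $\{|\mathcal Q'|\le\rho_0\}$. This follows by scaling by the different and using the inverse different of the maximal order of $\mathbb D$.

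In the orthogonal sum $(\mathbb V\oplus V,\operatorname{Tr}\mathcal Q')\oplus N[1/p]$, the subspace $I=\{(-\ell,\ell):\ell\in V\}$ is isotropic. We have
$$I^\perp=\{(x-\ell,\ \ell+\nu):x\in\mathbb V,\ \ell\in V,\ \nu\in U\},\qquad I^\perp/I=\mathcal D.$$
The operation $\mathfrak L\mapsto\operatorname{im}(\mathfrak L\cap I^\perp\to\mathcal D)$ on lattices commutes with duality, because $(\mathfrak L\cap I^\perp)^\vee=\mathfrak L^\vee+I$. Apply it to $\mathfrak B\oplus N$. We find that
$$\Lambda_0:=\{\operatorname{dist}<\rho_0\}\ \text{ is integral},\qquad \Lambda_0^\vee=\{\operatorname{dist}\le\rho_0\}.$$

If $\rho<\rho_0$, then (2.3) gives $\Lambda^\vee\subset\Lambda_0$. So $\Lambda^\vee$ is integral, and $\Lambda^\vee\subset\Lambda$. If $\rho>\rho_0$, then $\Lambda_0^\vee\subset\Lambda$, so $\Lambda^\vee\subset\Lambda_0\subset\Lambda$. Since $Q$ is integral on $\Lambda$, in either case $\Lambda$ is even and self-dual.

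A quadratic space over $\mathbb Q_p$ containing an even self-dual lattice has Weil index $1$, for an unramified additive character. This would apply to both $V\oplus U$ and $\mathbb V\oplus U$. But the non-isomorphic hermitian lines $V$ and $\mathbb V$ have opposite Weil indices. This contradiction proves $\rho=\rho_0$.

With $a=\operatorname{dist}(x+\nu)$, we obtain
$$\lambda(x+\nu)=\max\bigl(0,\Psi(a)-\Psi(\rho_0)\bigr)=\int_L\max\left(0,\frac1{\max(a,|\mathcal Q(\ell)|)}-\frac1{\rho_0}\right)d\ell.$$
If $a=\infty$, this vanishes, as required. Otherwise, translating by a vector attaining $\operatorname{dist}(x+\nu)$ gives the integral in the theorem. ∎

## 3. The global formula

We return to the notation of §1.2.

### 3.1. Whittaker derivatives

Let $\mathfrak p\mid p$ be nonsplit, with $\mathfrak P$ the prime above it. Let $\mathbb V_{\mathfrak p}$ be the hermitian line not isomorphic to $V_{\mathfrak p}$. Use $\mathcal K$, $d\ell$, $q$ and $\delta$ as in §2.1.

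For a Schwartz function $\phi$ on $V_{\mathfrak p}$, the local factor of $\mathcal E_\alpha$ is
$$W_\alpha(s,\phi)=\gamma(V_{\mathfrak p})\int_{F_{\mathfrak p}}\max(1,|b|)^{-s}\int_{V_{\mathfrak p}}\phi(\ell)\psi\bigl(b(\mathcal Q(\ell)-\alpha)\bigr)\,d_\psi\ell\,db.$$
Here $\gamma$ is the Weil index, and both measures are self-dual. The same formula defines $W_\alpha$ for functions on $\mathbb V_{\mathfrak p}$.

**Lemma 3.1.** *Suppose $\alpha\ne0$ is not represented by $V_{\mathfrak p}$. Let $\phi'$ be a Schwartz function on $\mathbb V_{\mathfrak p}$ whose value on the conic $\mathcal Q=\alpha$ is the constant*
$$\mathcal J=[E_{\mathfrak P}:\mathbb Q_p]\log p\int_{V_{\mathfrak p}}\phi(\ell)\,\mathcal K(\alpha-\mathcal Q(\ell))\,d\ell.$$
*Then $W_\alpha(0,\phi)=0$ and $W'_\alpha(0,\phi)=-\frac12W_\alpha(0,\phi')$.*

*Proof.* On the support of $\phi$, the element $a=\mathcal Q(\ell)-\alpha$ stays in a compact subset of $F_{\mathfrak p}^\times$. For $\operatorname{Re}s>1$,
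$$\int\max(1,|b|)^{-s}\psi(ab)\,db=(1-q^{-s})\,q^{-\delta/2}\sum_{i=0}^{\operatorname{ord}a+\delta}q^{i(1-s)}.$$
This expression vanishes at $s=0$. Its derivative there is $\mathcal K(a)\log q/\operatorname{vol}(\mathcal O_{F_{\mathfrak p}}^\times)$.

The pushforward of $d_\psi\ell$ under $\mathcal Q$ is $c_0\,db$ on the represented coset of the norm group. The constant $c_0$ is the same for both hermitian lines, since scaling $\mathcal Q$ by $a$ scales $d_\psi\ell$ by $|a|$.

The norm group has index two, and $\mathcal Q(p\ell)=p^2\mathcal Q(\ell)$. If $e$ is the ramification index of $F_{\mathfrak p}/\mathbb Q_p$, it follows that
$$d_\psi\ell=c_0\,e\operatorname{vol}(\mathcal O_{F_{\mathfrak p}}^\times)\,d\ell.$$
Since $e\log q=\frac12[E_{\mathfrak P}:\mathbb Q_p]\log p$, we get $W'_\alpha(0,\phi)=\frac12\gamma(V_{\mathfrak p})c_0\mathcal J$.

Fourier inversion gives $W_\alpha(0,\phi')=\gamma(\mathbb V_{\mathfrak p})c_0\mathcal J$. The two Weil indices are opposite. ∎

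### 3.2. Averaging over a CM orbit

Let $T^1$ be the norm-one torus of $E/F$, viewed over $\mathbb Q$. The following framework covers both applications.

Let $\mathsf A$ be an abelian variety over $\overline{\mathbb Q}\subset\mathbb C$, and put $H=H_1(\mathsf A,\mathbb Z)$. Suppose we are given the following data.

* **(G1)** An even unimodular lattice $N\subset\operatorname{End}(H)$ with $x\circ x=Q(x)$, and an orthogonal decomposition $N_{\mathbb Q}=V\oplus U$. Put $L=N\cap V$.
* **(G2)** A $\mathbb Q$-torus $T\subset\mathrm{GL}(H_{\mathbb Q})$ through which the Hodge structure factors. It centralizes $U$ and acts on $V$ by conjugation through $T/\mathbb G_m\cong T^1$. The Hodge types of $V$ are $(-1,1)$ and $(1,-1)$ at the two embeddings $\iota,\bar\iota$ over the negative place, and $(0,0)$ elsewhere.

Then $\mathsf A$ has complex multiplication, and $U$ and $T(\mathbb Q)$ act by quasi-endomorphisms. For $h\in T(\mathbb A_f)$, let $\mathsf A_h$ be the isogenous variety with lattice $hH$.

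An embedding $j:\overline{\mathbb Q}\to\overline{\mathbb Q}_p$ determines a reduction of $\mathsf A$. Through $j\circ\iota$, it also determines primes $\mathfrak P\mid\mathfrak p$ of $E$ and $F$. Let $\mathbb V_j$ be the space of quasi-endomorphisms of the reduction whose realizations lie in $V\otimes\mathbb Q_l$ for every $l\ne p$, and in $D_{\rm cris}(V\otimes\mathbb Q_p)$. We assume one more condition.

* **(G3)** If $\mathfrak p$ is nonsplit, then $(\mathbb V_j,Q)$ is positive definite of dimension $2d$.

Given $m>0$ and $\mu\in L^\vee$, choose $\nu\in U$ with $\mu+\nu\in N$. Put
$$I_j(h)=\sum_{x\in\mathbb V_j,\ Q(x)=m}\lambda_h(x+\nu).$$
Here $\lambda_h$ is the lifting length for the abelian scheme $\mathsf A_h$, normalized as in §2.1. It is zero on quasi-endomorphisms that are not endomorphisms of the reduction.

The function $I_j$ descends to $[T^1]=T^1(\mathbb Q)\backslash T^1(\mathbb A_f)$. We give this group volume one.

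**Proposition 3.2.**
$$[E_{\mathfrak P}:\mathbb Q_p]\log p\int_{[T^1]}I_j(h)\,dh=c_{L,\mathfrak p}(m,\mu).$$

*Proof.* Conjugation by $T(\mathbb Q)$ preserves $\mathbb V_j$, and $T^1(\mathbb Q)$ spans $E$. So $\mathbb V_j$ is an $E$-vector space.

By the theory of complex multiplication, an open subgroup of Galois acts through $T(\mathbb Q_p)$, and its Hodge–Tate cocharacter is the Hodge cocharacter. Thus $V\otimes\mathbb Q_p$ has nonzero Hodge–Tate weights only at $j\iota$ and $j\bar\iota$.

If $\mathfrak p$ splits, then $D_{\rm cris}(V_{\mathfrak P})$ is isoclinic of nonzero slope. The space $\mathbb V_j\otimes_EE_{\mathfrak P}$ embeds in its Frobenius invariants, so $\mathbb V_j=0$. Both sides of the proposition vanish.

Suppose $\mathfrak p$ is nonsplit. Work over a sufficiently large finite extension of $W(\overline{\mathbb F}_p)[1/p]$. For primes $\mathfrak q\mid p$ other than $\mathfrak p$, the representation $V_{\mathfrak q}$ is crystalline with weights zero, hence trivial. Theorem 2.1 therefore applies to $\mathsf A_h[p^\infty]$, the lattice $hN_ph^{-1}$ and the hermitian line $V_{\mathfrak p}$.

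By (G3) and Theorem 2.1, $\mathbb V_j$ is a totally positive hermitian line. It differs from $V$ at $\mathfrak p$ and agrees with $V$ at every other finite prime. By the Hasse principle, it represents exactly the totally positive $\alpha$ with $\mathrm{Diff}(\alpha)=\{\mathfrak p\}$.

At a prime $l\ne p$, the quasi-endomorphism $x+\nu$ is integral on $\mathsf A_h$ exactly when $h^{-1}x\in\mu+L_l$. At $p$, we use Serre–Tate theory and Theorem 2.1. Writing $x^{\mathfrak p}$ for the components of $x$ away from $\mathfrak p$, we obtain
$$\lambda_h(x+\nu)=\int_{V_{\mathfrak p}}\phi_\mu(h^{-1}x^{\mathfrak p},\ell)\,\mathcal K\bigl(\mathcal Q(x)-\mathcal Q(\ell)\bigr)\,d\ell.\tag{3.1}$$

Fix $\alpha$ with $\mathrm{Diff}(\alpha)=\{\mathfrak p\}$. Write $\phi_\mu$ as a finite sum of tensors $\phi^{\mathfrak p}\otimes\phi$. For each, choose $\phi'$ as in Lemma 3.1. The factorization of Fourier coefficients gives
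$$\mathcal E'_\alpha(\tau,0,\phi^{\mathfrak p}\otimes\phi)=-\tfrac12\,\mathcal E_\alpha(\tau,0,\phi^{\mathfrak p}\otimes\phi').$$
The Eisenstein series on the right is the coherent one attached to $\mathbb V_j$. By the Siegel–Weil formula, it is twice the average of the theta series over $[T^1]$ (see [BKY, §4]). Hence
$$c(\alpha,\phi^{\mathfrak p}\otimes\phi)=\int_{[T^1]}\sum_{x\in\mathbb V_j,\ \mathcal Q(x)=\alpha}(\phi^{\mathfrak p}\otimes\phi')(h^{-1}x)\,dh.$$
Sum over the tensors and over all such $\alpha$ of trace $m$. Comparison with (3.1) proves the proposition. ∎

### 3.3. Proofs of Theorem A and Corollary B

Embed $L$ primitively in an even unimodular lattice $N$ of signature $(n,2)$, and let $U=V^\perp$. The integral model for $L$ is the normalization of the smooth integral model for $N$ in the Shimura variety for $L$. It carries the Kuga–Satake abelian scheme of $N$.

An endomorphism of this scheme over a connected base is *special* if its realizations lie in those of $N$. It suffices to check this at one geometric point [AGHM, §4.3].

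Choose $\nu\in U$ with $\mu+\nu\in N$. The finite unramified stack $\mathcal Z(m,\mu)$ classifies special endomorphisms $x+\nu$ with $x\perp U$ and $Q(x)=m$. For maximal $L$, these are the models and divisors of [AGHM, §§4.4–4.5]. For other $L$, we take this as the definition; the result is independent of $N$.

Let $T\subset\mathrm{GSpin}(V)$ be the inverse image of $T^1$. The generic fibre of $\mathcal Y$ is the Shimura variety over $E$ with complex points $T(\mathbb Q)\backslash T(\mathbb A_f)/K_T$, for a compatible level $K_T$. The stack $\mathcal Y$ is the normalization of $\operatorname{Spec}\mathcal O_E$ in it.

The Kuga–Satake variety at the base point has homology the Clifford algebra of $N$. Left multiplication gives (G1) and (G2). The fibre at the point $h$ is $\mathsf A_h$.

Condition (G3) is the positivity of special endomorphisms together with their full rank at nonsplit primes [AGHM, §§4.3, 5.4]. The rank statement concerns only the isogeny class. It is a case of the Tate theorem for special endomorphisms [KM, Appendix A]: at a nonsplit prime, a power of Frobenius acts on $V$ through a norm-one unit of $E$, which is a root of unity.

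The pullback of $\mathcal Z(m,\mu)$ to the valuation ring of the point $h$ is the disjoint union of the lifting loci of the endomorphisms $x+\nu$. Its length, normalized by $v(p)=1$, is $I_j(h)$. Summing over the points of $\mathcal Y$ over $\overline{E}_{\mathfrak P}$ gives
$$(\mathcal Z(m,\mu)\cdot\mathcal Y)_{\mathfrak P}=[E_{\mathfrak P}:\mathbb Q_p]\log p\cdot\deg\mathcal Y\int_{[T^1]}I_j(h)\,dh.$$
Proposition 3.2 now proves Theorem A. ∎

For Corollary B, the coefficients used in [AGHM] are $a(m,\mu)=-\Lambda(0,\chi)c_L(m,\mu)$ for $m>0$. By [BKY, Theorem 1.1], the archimedean part of $[\widehat{\mathcal Z}(f):\mathcal Y]/\deg\mathcal Y$ is
$$\frac1{\Lambda(0,\chi)}\Bigl(-\mathcal L'(0,\xi(f))+\sum_{m\ge0,\ \mu}c_f^+(-m,\mu)a(m,\mu)\Bigr).$$
By Theorem A, the finite part cancels exactly the terms with $m>0$. Since the lattice in [AGHM] is maximal, only $\mu=0$ contributes when $m=0$. ∎

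## 4. Hilbert modular surfaces

**The lattices.** For $S\in\mathcal H(\mathbb C)$, let $N_S$ be the lattice of endomorphisms of $H_1(S,\mathbb Z)$ that are self-adjoint for the polarization. It is identified with the lattice of alternating forms on $H_1(S,\mathbb Z)$. The form $Q=-\mathrm{Pf}$, where $\mathrm{Pf}(1)=1$, is even and unimodular. Putting $\bar z=\frac12\operatorname{tr}(z)-z$, we have $z\bar z=\mathrm{Pf}(z)$.

Let $U=F_0$. Its orthogonal complement $V$ consists of the $F_0$-antilinear elements, and $Q(x)=x^2$ on $V$. Put $L_S=N_S\cap V$. Then $L_S^\vee=N_S/\mathcal O_{F_0}$.

The divisor $T_m$ is locally the sum, over pairs $\pm x\in L_S^\vee$ with $Q(x)=m/D$, of the curves on which $x$ is a Hodge class. For prime $D$, the different of $F_0$ has a totally positive generator. In that case, $\mathcal H$ and $T_m$ are the stack and divisor of [Y1].

**The integral divisors.** Let $\mathcal Z_m\to\mathcal H$ classify Rosati-symmetric endomorphisms modulo $\mathcal O_{F_0}$ whose antilinear part has square $m/D$. This map is finite and unramified. As a cycle, its generic fibre is $2T_m$.

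The lifting locus of a symmetric homomorphism from an abelian surface to its dual is cut out by one equation [Oo, §2.3]. Also, $\mathcal H$ is flat and normal, with dense ordinary locus in each special fibre [DP, Yu]. So $\mathcal Z_m$ defines a Cartier divisor.

This divisor has no vertical component. Otherwise, an antilinear symmetric isogeny $x$ would deform over the whole special fibre of the Serre–Tate torus at an ordinary point. The character group of that torus is $\mathsf T\otimes_{\mathcal O_{F_0}\otimes\mathbb Z_p}\mathsf T$, where $\mathsf T$ is the étale Tate module. We would then have $xa\otimes b=a\otimes xb$ for all $a,b\in\mathsf T$. The left side is antilinear in $a$ and the right side is linear, which is impossible. Therefore
$$\mathcal Z_m=2\mathcal T_m.$$

**Proof of Theorem C.** Let $S\in\mathrm{CM}(\mathcal O)$, and let $T$ be the torus of elements $r\in K^\times$ with $r\bar r\in\mathbb Q^\times$. Then $V$ is a hermitian line over the quartic reflex field $E$, and $T/\mathbb G_m=T^1$ [HY; BKY, §6].

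Take $\mathsf A=S^2$, and embed $N_S$ by
$$z\mapsto\begin{pmatrix}0&z\\-\bar z&0\end{pmatrix}.$$
This gives (G1) and (G2). The matrix lifts exactly when $z$ lifts. The space $\mathbb V_j$ consists of the antilinear symmetric quasi-endomorphisms of the reduction of $S$.

If $\mathfrak p$ is nonsplit, then $D_{\rm cris}(N_S\otimes\mathbb Q_p)$ has slope zero, so the reduction is supersingular. Its endomorphisms then span the endomorphism algebra of each rational Tate module. Hence $\dim\mathbb V_j=4$. Positivity of the Rosati involution gives the rest of (G3).

The set $\mathrm{CM}(\mathcal O)$ is Galois-stable and is a union of $T(\mathbb A_f)$-orbits. Both $|\operatorname{Aut}S|$ and $\sum_\mu c_{L_S}(m/D,\mu)$ are constant on each orbit.

For any embedding $j$, the contribution of $p$ to $\mathcal Z_m\cdot\mathcal{CM}(\mathcal O)$ is
$$\log p\sum_S\frac1{|\operatorname{Aut}S|}\sum_\mu I_j(S),$$
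where $I_j(S)$ is formed with the parameters $(m/D,\mu)$.

Average over all $j$, using Haar measure on $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$. On a given orbit, the induced prime is $\mathfrak P$ with probability $[E_{\mathfrak P}:\mathbb Q_p]/4$. Applying Proposition 3.2 to each orbit and summing over $p$ gives
$$\mathcal Z_m\cdot\mathcal{CM}(\mathcal O)=\frac14\sum_S\frac1{|\operatorname{Aut}S|}\sum_\mu c_{L_S}(m/D,\mu).$$
Dividing by two proves the theorem. ∎

**Comparison with Yang's formula.** Suppose that $\mathcal O=\mathcal O_K$ and the hypotheses of [BY] hold. By [BKY, §6], the relevant Eisenstein series is that of $(\mathcal O_E,-x\bar x/\sqrt{\tilde D})$, for which
$$\Lambda(0,\chi)\sum_\mu c_L(m/D,\mu)=4b_m.$$
By the class number formula, the weighted size of $\mathrm{CM}(\mathcal O_K)$ is $4h_K/(h_{F_0}w_K)=\Lambda(0,\chi)$, where $w_K$ is the number of roots of unity in $K$. Theorem C then becomes $\mathcal T_m\cdot\mathcal{CM}(K)=\frac12b_m$. The main theorem of [Y1] is contained in the case $m=1$.
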